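\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={425pt,650pt},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{quest}{Question}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\begin{document}

\title[A homogenization criterion in the plane]{A criterion for random homogenization of nonconvex Hamilton--Jacobi equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which coercive Hamiltonians $H(p)$ on $\R^2$ homogenize in every stationary ergodic potential. First, we show that saddle points are not the only obstruction. A periodic potential can turn a single well into a double well, and random homogenization then fails, for example for the polynomial $p_1^2+(p_2-p_1^2)^2$, which has one critical point. Second, we identify the exact condition for Hamiltonians with a line of symmetry and finitely many minimum points. Homogenization holds in all stationary ergodic potentials if and only if $H$ is star-shaped, and if and only if all periodic effective Hamiltonians have connected sublevel sets. Some remaining questions are stated at the end.
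\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
For $\ep>0$, consider the viscosity solution of
\begin{equation}\label{HJ}
\begin{cases}
u^\ep_t+H(Du^\ep)-V\left(\frac x\ep,\omega\right)=0 &\text{in } \R^n\times(0,\infty),\\
u^\ep(x,0)=g(x) &\text{on } \R^n.
\end{cases}
\end{equation}
Throughout, $H$ is continuous and coercive. By a \emph{random potential} we mean a field $V$ that is stationary and ergodic under the translations of $\R^n$, with a deterministic bound and modulus of continuity. Let $v_\lambda(\cdot,p)$ be the bounded solution of
\begin{equation}\label{disc}
\lambda v_\lambda+H(p+Dv_\lambda)-V=0\quad\text{in }\R^n.
\end{equation}
As in \cite{ATY2}, $H-V$ is called \emph{regularly homogenizable} if there is a deterministic function $\ol H$ such that, for all $p$ and $R$, almost surely,
\[
\lim_{\lambda\to0}\ \max_{|x|\le R/\lambda}\left|\lambda v_\lambda(x,p)+\ol H(p)\right|=0.
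\]
In that case $u^\ep$ converges almost surely, locally uniformly, to the solution of $u_t+\ol H(Du)=0$. For $\Z^n$-periodic $V$ this always happens \cite{LPV}, and $\ol H(p)$ is the only constant for which $H(p+Dw)=V+\ol H(p)$ has a periodic solution.

In the random setting the answer depends on $H$. It is positive for convex $H$ by Souganidis \cite{S} and Rezakhanlou, Tarver \cite{RT}, and for quasiconvex $H$ by Davini, Siconolfi \cite{DS} and Armstrong, Souganidis \cite{AS}; see also \cite{G2}. If $n=1$, no assumption is needed, by Armstrong, Tran, Yu \cite{ATY2} and Gao \cite{G1}. For $n\ge2$, Armstrong, Tran, Yu \cite{ATY1} treated $(|p|^2-1)^2$. Qian, Tran, Yu \cite{QTY} and Gao \cite{G2} extended this to classes in which $\ol H$ is a min-max combination of quasiconvex and quasiconcave effective Hamiltonians. Under a finite range of dependence, Armstrong, Cardaliaguet \cite{AC} covered positively homogeneous Hamiltonians, and Feldman, Souganidis \cite{FS} covered those with strictly star-shaped sublevel sets.

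In the other direction, Ziliotto \cite{Z} found a planar equation \eqref{HJ} that does not homogenize, and \cite{FS} showed that any strict saddle point of $H$ leads to such an example. This suggested that saddle points might be the only obstruction. Gao \cite{G2} conjectured as much for a class of Hamiltonians of min-max form. Qian, Tran and Yu conjectured that all radial Hamiltonians homogenize \cite[Conjecture 2]{QTY}. They also proposed that the random problem should be approached through the shape of the periodic effective Hamiltonians.

\subsection{Main results}
From now on $n=2$. We call $H$ \emph{star-shaped} if there is $p_0$ such that $s\mapsto H(p_0+sp)$ is nondecreasing on $[0,\infty)$ for every $p$. Consider the following assumptions.
\begin{itemize}
\item[(H1)] $H$ attains its minimum at finitely many points.
\item[(H2)] $H$ is invariant under the reflection across some line.
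\end{itemize}

\begin{thm}\label{main}
Let $H\in C(\R^2)$ be coercive and satisfy {\rm(H1)--(H2)}. The following are equivalent.
\begin{itemize}
\item[(i)] $H$ is star-shaped.
\item[(ii)] $H-V$ is regularly homogenizable for every random potential $V$.
\item[(iii)] For every random potential $V$ and every bounded Lipschitz $g$, almost surely $u^\ep$ converges pointwise as $\ep\to0$.
\item[(iv)] For every continuous $\Z^2$-periodic $V$, all sublevel sets of $\ol H$ are connected.
\end{itemize}
\end{thm}

The main construction shows that (i) is necessary (Theorems \ref{thm:per} and \ref{thm:ran}). It uses no critical point of $H$ other than the minimum. For instance, it applies to
\begin{equation}\label{ros}
H(p)=p_1^2+(p_2-p_1^2)^2,
\end{equation}
since $H(2,8)>H(4,16)$. This polynomial is $|p|^2$ composed with a diffeomorphism of the plane. Symmetry is used only to produce two oppositely oriented defects of star-shapedness, and both theorems are stated without it. That (i) is sufficient (Theorem \ref{thm:star}) needs neither (H1) nor (H2), and no mixing condition.

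Assumption (H1) cannot be dropped, because $(|p|^2-1)^2$ always homogenizes. We do not know whether (H2) can be dropped. Section \ref{sec:end} discusses this and records the consequences for the conjectures and questions of \cite{QTY}.

We borrow several ideas. The random arrangement of long segments in Section \ref{sec:ran} is that of \cite{Z,FS}. In the viscous setting, Jin \cite{J} placed such an arrangement on top of a periodic medium from Kosygina, Yilmaz \cite{KY}. Section \ref{sec:star} uses the half-plane problem of \cite{AC,FS}. Its plan, which is to collect the slopes of ergodic stationary solutions and interpolate linearly across the gaps, comes from one-dimensional particle systems \cite{BGRS}. See also Cardaliaguet, Souganidis \cite{CS} for correctors at extreme slopes.

All equations are understood in the viscosity sense, and $D^+$, $D^-$ denote super- and subdifferentials. We write
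\[
h^+(r)=\max_{|p|\le r}H(p),\qquad h^-(r)=\min_{|p|\ge r}H(p).
\]
By \emph{strict comparison} we mean the following standard fact. If $u,v$ are Lipschitz, $H(Du)\le V+\mu$ and $H(Dv)\ge V+\mu'$ in an open set, and $\mu<\mu'$, then $u-v$ has no local maximum there.

\section{Double wells created by periodic potentials}\label{sec:per}

\subsection{Overhangs}
Suppose for the moment that
\begin{equation}\label{uniq}
H(0)=0<H(p)\quad\text{for all }p\ne0.
\end{equation}

\begin{defn}
Let $p=\alpha q\neq0$ with $\alpha>1$ and $H(p)<H(q)$, and let $\nu$ be a unit vector orthogonal to $p$. The triple $(q,p,\nu)$ is an overhang if one of the following holds.
\begin{itemize}
\item[(a)] A path in $\{\xi:\xi\cdot\nu\le0,\ H(\xi)<H(q)\}$ joins $p$ to the half-line $(-\infty,0]p$.
\item[(b)] A path in $\{\xi:\xi\cdot\nu\ge0,\ H(\xi)>H(p)\}$ joins $q$ to infinity.
\end{itemize}
The sign of the overhang is the sign of $\det(p,\nu)$.
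\end{defn}

\begin{lem}\label{lem:hex}
If \eqref{uniq} holds and $H$ is not star-shaped, then $H$ has an overhang.
\end{lem}

\begin{proof}
After a rotation, $H(re_1)>H(r'e_1)$ for some $0<r<r'$. Choose $R>r'$ with $h^-(R)>H(re_1)$. The closed upper half-disc of radius $R$ is covered by the open sets $\{H<H(re_1)\}$ and $\{H>H(r'e_1)\}$. Its boundary consists of four consecutive arcs: $[-R,0]e_1$, $[0,r]e_1$, $[r,R]e_1$ and the semicircle. By the Hex theorem \cite{Ga}, applied on a fine grid, there is a path in the half-disc that either joins the third arc to the first within the first set, or joins the second arc to the fourth within the second set.

In the first case the path starts at some $p\in(r,R]e_1$, and $(re_1,p,-e_2)$ satisfies (a). In the second it starts at some $q\in(0,r]e_1$. Continuing it radially, we see that $(q,r'e_1,e_2)$ satisfies (b).
\end{proof}

We work under either of the following assumptions.
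\begin{itemize}
\item[(H3)] $H$ has finitely many minimum points, and at least two.
\item[(H4)] $H$ satisfies \eqref{uniq} and has overhangs of both signs.
\end{itemize}

\begin{thm}\label{thm:per}
Assume {\rm(H3)} or {\rm(H4)}. Then there are smooth $\Z^2$-periodic potentials, of arbitrarily large oscillation, for which $\ol H$ is positive on a straight line and takes negative values on both sides of it.
\end{thm}

The potentials are made of parallel copies of the following object.

\begin{defn}
A channel for $H$ consists of orthonormal coordinates whose axes have rational directions, numbers $T,L_0,\delta,A>0$, $\Lambda\in\R$ and $M>|\gamma|$, vectors $P^0,P^1$ with $P^0_1<\gamma<P^1_1$, a smooth function $W\le\Lambda$, two $A$-Lipschitz functions $u^0,u^1$, and a Lipschitz function $v$, such that
\begin{itemize}
\item[(C1)] $W$, $u^i-P^i\cdot x$ and $v-\gamma x_1$ are $T$-periodic in $x_1$, and $W=\Lambda$, $u^i=P^i\cdot x$ for $|x_2|\ge L_0$;
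\item[(C2)] $H(Du^i)\le W-\delta$ and $H(Dv)\ge W+\delta$ in $\R^2$;
\item[(C3)] $h^+(A)+\delta\le\Lambda<h^-(M)$;
\item[(C4)] $v-\gamma x_1-(M^2-\gamma^2)^{1/2}|x_2|$ is bounded.
\end{itemize}
\end{defn}

Thus a channel carries subsolutions with longitudinal slopes $P^0_1$ and $P^1_1$, while $v$ rules out the slope $\gamma$ between them.

\begin{prop}\label{prop:chan}
Assume {\rm(H3)} or {\rm(H4)}. Then $H$ has a channel. Moreover, $\Lambda$ can be taken arbitrarily large while the coordinates and $\gamma$ stay fixed.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:per}, given Proposition \ref{prop:chan}]
We use the coordinates of the channel. Since the axes are rational, the original integer lattice is contained in $d\Z^2$ for some $d>0$. Replace $W,u^i,v$ by $W(Nx)$, $u^i(Nx)/N$, $v(Nx)/N$, with $N$ chosen so that afterwards $d/T$ is an integer and $L_0<d/4$. Extend $W$ and $u^i-P^i\cdot x$ periodically in $x_2$ from the strip $|x_2|\le d/2$. This gives a $d\Z^2$-periodic potential $V_0\le W$ and $A$-Lipschitz functions $\tilde u^i$ with
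\begin{equation}\label{tilde}
H(D\tilde u^i)\le V_0-\delta,\qquad \tilde u^i-P^i\cdot x\ \text{ is $d\Z^2$-periodic}.
\end{equation}
Hence the effective Hamiltonian of $H-V_0$ satisfies $\ol H(P^i)\le-\delta$.

Now let $p_1=\gamma$. If $|p|\ge M$, then $\ol H(p)\ge H(p)-\Lambda>0$. If $|p|<M$ and $w$ is a periodic corrector, then $p\cdot x+w-v$ attains its maximum by (C1) and (C4). Strict comparison gives $\ol H(p)\ge\delta$.

Finally, $\max V_0=\Lambda$, while (C2) at a minimum point of $v-\gamma x_1$ gives $\min V_0\le H(\gamma,0)$.
\end{proof}

\subsection{Basic case}
\begin{proof}[Proof of Proposition \ref{prop:chan} under {\rm(H3)}]
We may assume that $\min H=0$. Take minimum points $P^0,P^1$ with $P^0_1<P^1_1$, exchanging the axes if necessary. Choose $\gamma\in(P_1^0,P_1^1)$ so that the line $\{p_1=\gamma\}$ contains no minimum point, and let $2\delta$ be the minimum of $H$ on this line. Take $A\ge\max_i|P^i|$, any $\Lambda\ge h^+(A)+\delta$, and $M$ with $h^-(M)\ge\Lambda+\delta$. Set
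\[
u^i=P^i\cdot x,\qquad v=\gamma x_1+(M^2-\gamma^2)^{1/2}|x_2|.
\]
Any smooth $W=W(x_2)$ with $\delta=W(0)\le W\le\Lambda$ and $W=\Lambda$ for $|x_2|\ge1$ completes the channel.
\end{proof}

\subsection{The case of a single well}
Here $u^0=0$. The functions $u^1$ and $v$ will be close to $\ell$ and $\ell/\alpha$, where $\ell$ is piecewise linear and $H(D\ell)<H(D\ell/\alpha)$. The difficulty is to bend $v$ steeply upward on both sides of a strip. This creates subgradients at which $H$ is small, and they are admissible only where $u^1$ is nearly constant. We place them on two interlocking families of level lines of $\ell$, along which $u^1$ can be flattened. The overhangs are needed at one end of each line.

\begin{proof}[Proof of Proposition \ref{prop:chan} under {\rm(H4)}]
The construction has six steps.

\step{1} We first put the overhangs in a common form. Given an overhang with normal $\nu$, for every $\alpha>1$ close to $1$ there are a vector $p\ne0$ on its ray and polygonal paths $a,q:[0,1]\to\R^2$ such that
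\begin{equation}\label{paths}
\begin{cases}
a(0)=p=\alpha q(0),\qquad a(1)\in(-\infty,0]p,\\
a(s)\cdot\nu\le0\le q(s)\cdot\nu,\\
\max\{H(p),H(a(s))\}<H(q(s)).
\end{cases}
\end{equation}
In case (a), replace $q$ by the maximum point of $H$ on $[q,p]$ closest to $p$. Then $H<H(q)$ on $(q,p]$, so $p$ can be replaced by $\alpha q$. Let $q(s)$ be constant and let $a$ be the path in (a). In case (b), replace $p$ by the minimum point of $H$ on $[q,p]$ closest to $q$. Then $H>H(p)$ on $[q,p)$, so $q$ can be replaced by $p/\alpha$. Keep $a=p$ while $q(s)$ follows the path in (b) until $H(q(s))>h^+(|p|)$. Then move $a$ straight to $0$. The paths can be taken polygonal because they lie in relatively open subsets of half-planes.

Fix one $\alpha$ for a positive and a negative overhang, and mark their data by $\pm$. A small rotation of $(p,\nu,a,q)$ preserves \eqref{paths}. We may therefore assume that $p^+,p^-$ are linearly independent and that $p^+-p^-$ has a rational direction. Choose positively oriented orthonormal coordinates in which $p^+_1=p^-_1=b>0$. The signs of the overhangs then say that
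\begin{equation}\label{signs}
\nu^+_2>0>\nu^-_2.
\end{equation}
Set $P^0=0$, $P^1=(b,0)$, $\gamma=b/\alpha$ and $T=2/b$. Choose $\eta>0$ so that, for both signs and all $s$,
\begin{equation}\label{slack}
\max_{\ol B_{3\eta}(p)\cup\ol B_{3\eta}(a(s))}H<\min_{\ol B_{3\eta}(q(s))}H.
\end{equation}
The balls $\ol B_{3\eta}(q(s))$ stay at some distance $c_1>0$ from the origin.

\step{2} We define preliminary functions $u_0,v_0$. Let
\[
\ell(x)=p^+\cdot x\ \text{ for }x_2\le0,\qquad \ell(x)=p^-\cdot x\ \text{ for }x_2\ge0.
\]
Let $\rho=1/(4\max|p^\pm|)$. A number $L>2\rho$ will be fixed in Step 3. For $k\in\Z$, let $z_k$ be the point of $\{\ell=k\}$ at height $-L$ if $k$ is even, and at height $L$ if $k$ is odd. Let $\Gamma_k$ be the part of the broken line $\{\ell=k\}$ that runs from $z_k$ to height $2L$ if $k$ is even, and to height $-2L$ if $k$ is odd. Put $Z=\{z_k\}$ and $\Gamma=\bigcup\Gamma_k$. Different $\Gamma_k$ are at least $4\rho$ apart.

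Near $z_k$ we use the data with sign $+$ if $k$ is even and with sign $-$ if $k$ is odd, and we omit the sign. By \eqref{signs}, $\Gamma_k$ leaves $z_k$ in the direction $\nu$.

Since $\int_0^1dr/r=\infty$, there are $\rho_0\in(0,\rho/2)$ and a smooth $\sigma:[0,\infty)\to[0,1]$ with
\[
\sigma=1\text{ on }[0,\rho_0],\qquad \sigma=0\text{ on }[\rho/2,\infty),\qquad r|\sigma'(r)|\le\eta/K,
\]
where $K$ is a common Lipschitz constant of the paths. In $B_\rho(z_k)$, write $y=x-z_k$ and $s=\sigma(|y|)$, and set
\[
u_0=k+\max\{p\cdot y,\ a(s)\cdot y\},\qquad v_0=\frac k\alpha+q(s)\cdot y+\eta|y|.
\]
Outside these balls, set $u_0=\ell$ and $v_0=\ell/\alpha+\eta\dist(\cdot,Z)$. The definitions agree for $\rho/2\le|y|<\rho$. The function $u_0$ has a Lipschitz constant $A_0$ independent of $L$.

The gradients of $a(s)\cdot y$ and $q(s)\cdot y$ differ from $a(s)$ and $q(s)$ by at most $\eta$. Consider a point with $x_2\ne0$ and parameter $s$, where $s=0$ outside the balls. In a neighborhood of this point,
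\begin{equation}\label{base}
D^+u_0\subset\ol B_{3\eta}(p)\cup\ol B_{3\eta}(a(s)),\qquad D^-v_0\subset\ol B_{3\eta}(q(s)).
\end{equation}
Also, \eqref{paths} gives
\begin{equation}\label{onG}
u_0=k\ \text{ and }\ v_0\ge\frac k\alpha+\eta\dist(\cdot,Z)\ \text{ on }\Gamma_k,\qquad u_0\ge k\ \text{ in }B_{\rho_0}(z_k).
\end{equation}

\step{3} We define $v$. Put $A=3A_0$. Choose, in this order, any $\Lambda>h^+(A)$, then $M$ with $h^-(M)>\Lambda$, and then $L$ with $\eta L>MT+1$. Note that $M>A>\gamma$. For $y\in\Gamma_k$, let
\[
g(y)=\frac k\alpha+c\cdot(\text{length of $\Gamma_k$ between $z_k$ and $y$}).
\]
By \eqref{onG}, we can take $0<c<\min\{c_1,M\}$ so small that $g\le k/\alpha+1$ on $\Gamma_k$ and $g<v_0$ on $\Gamma\setminus Z$. On $Z$ we have $g=v_0$. Define
\[
\psi(x)=\min_{y\in\Gamma}\{g(y)+M|x-y|\}.
\]
The set $\Gamma$ is periodic and lies in a strip, and $g-\gamma y_1$ is periodic. Hence $\psi$ is finite and Lipschitz, and it has the behavior required in (C4).

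If $|x_2|\le2L$, there is a point of $\Gamma$ at the height of $x$, at most $T$ to its left. So $\psi\le\ell/\alpha+1+MT$ in this strip. In particular, $\psi<v_0$ on the three lines $x_2\in\{0,\pm2L\}$. Set
\[
v=\begin{cases}\min\{v_0,\psi\}&\text{for }|x_2|\le2L,\\ \psi&\text{for }|x_2|\ge2L,\end{cases}
\qquad U=\{\psi<v_0\}\cup\{|x_2|>2L\}.
\]
Then $v$ is Lipschitz and equals $\psi$ on the open set $U$. This set contains $\Gamma\setminus Z$ and the three lines.

Let $\xi\in D^-v(x)$. If $x\notin U$, then $v_0$ touches $v$ from above at $x$, so $\xi\in D^-v_0(x)$. If $x\in U$, let $y$ be a minimizer in the definition of $\psi(x)$. When $y\ne x$, we get $|\xi|=M$. When $y=x$, we have $x\notin Z$ because $g=v_0$ on $Z$. Then $\psi$ decreases at rate at least $c$ as we move back along $\Gamma$, so $|\xi|\ge c$. In summary,
\begin{equation}\label{subv}
|\xi|\ge c\ \text{ always},\qquad |\xi|=M\ \text{ if }x\in U\setminus\Gamma,\qquad \xi\in D^-v_0(x)\ \text{ if }x\notin U.
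\end{equation}

\step{4} We define $u=u^1$. By \eqref{uniq}, there is $c'\in(0,A_0]$ with $h^+(c')<h^-(c)$. Let $\chi(y)=c'(\rho_0/2-|y|)$, and choose $\rho_1>0$ so that $A_0|y|<\chi(y)$ for $|y|\le\rho_1$. By compactness, there is $\tau\in(0,\rho/2)$ such that the disjoint sets
\[
N_k=\{\dist(\cdot,\Gamma_k)\le2\tau\}
\]
satisfy $N_k\subset U\cup B_{\rho_1}(z_k)$. Put
\[
\hat u=k+\left(\frac{\dist(\cdot,\Gamma_k)}{\tau}-1\right)_+(u_0-k)\ \text{ in }N_k,\qquad \hat u=u_0\ \text{ elsewhere}.
\]
Since $|u_0-k|\le2\tau A_0$ in $N_k$, the function $\hat u$ is $A$-Lipschitz, however small $\tau$ is. Next put
\[
u=\max\{\hat u,\ k+\chi(x-z_k)\}\ \text{ in }B_{\rho_0}(z_k),\qquad u=\hat u\ \text{ elsewhere}.
\]
By \eqref{onG}, $k\le\hat u\le k+A_0|x-z_k|$ in $B_{\rho_0}(z_k)$. So $u=\hat u$ near the boundary of this ball, and $u=k+\chi(x-z_k)$ in $B_{\rho_1}(z_k)$. For $|x_2|\ge3L$ we have $u=\ell$. In that region, replace the argument $x_2$ of $\ell$ by $\operatorname{sgn}(x_2)(6L-|x_2|)_+$.

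Now $u$ is $A$-Lipschitz and equals $bx_1$ for $|x_2|\ge6L$. It is $c'$-Lipschitz near every point of $\Gamma$. A point outside $U$ lies either in some $B_{\rho_1}(z_k)$ or outside all the $N_k$. Near such a point, therefore, every supergradient of $u$ is a supergradient of $u_0$ or has length at most $c'$.

\step{5} We claim that every point $x$ has a neighborhood $O$ with
\begin{equation}\label{sep}
\sup\{H(\xi):\xi\in D^+u(y),\ y\in O\}<\inf\{H(\xi):\xi\in D^-v(y),\ y\in O\}.
\end{equation}
We use \eqref{subv} and Step 4. If $x\in\Gamma$, the claim follows from $h^+(c')<h^-(c)$. If $x\in U\setminus\Gamma$, it follows from $h^+(A)<h^-(M)$.

Let $x\notin U\cup\Gamma$, and let $t_0,t_1$ be the two sides of \eqref{sep} for the pair $(u_0,v_0)$. For small $O$, \eqref{slack} and \eqref{base} give $t_0<t_1$. Also $t_0\le h^+(A)$ and $t_1\ge h^-(c)$. Therefore
\[
\max\{t_0,h^+(c')\}<\min\{t_1,h^-(M)\},
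\]
and this implies \eqref{sep}.

\step{6} We define $W$. The left side of \eqref{sep} lies in $[0,\Lambda)$. So for each $O$ there is a number $t_O\in(0,\Lambda]$ strictly between the two sides. For $O=\{|x_2|>3L\}$ we take $t_O=\Lambda$. The functions $u-bx_1$ and $v-\gamma x_1$ are $T$-periodic in $x_1$. Modulo $T$, finitely many small neighborhoods cover $\{|x_2|\le3L\}$. Take a smooth periodic partition of unity $(\zeta_O)$ subordinate to the resulting cover, and set $W=\sum t_O\zeta_O$. Then (C1)--(C4) hold with $u^0=0$, $u^1=u$, $L_0=6L$ and some $\delta>0$.
\end{proof}

\section{Failure of random homogenization}\label{sec:ran}

\begin{thm}\label{thm:ran}
Assume {\rm(H3)} or {\rm(H4)}. There are a smooth random potential $V$, of arbitrarily large oscillation, a vector $\bar p$ and $\delta>0$ with the following property. If $g$ is Lipschitz and $g(x)=\bar p\cdot x$ in $B_1$, then for all small $t>0$, almost surely,
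\[
\liminf_{\ep\to0}u^\ep(0,t)\le-\frac{\delta t}2,\qquad \limsup_{\ep\to0}u^\ep(0,t)\ge\frac{\delta t}2.
\]
\end{thm}

\begin{proof}
Take $V_0,W,\tilde u^i,v$ from the proof of Theorem \ref{thm:per}, rescaled so that $d=1$. Let $\bar p$ be the point of $[P^0,P^1]$ with $\bar p_1=\gamma$. Since $|\bar p|\le A<M$, we have
\begin{equation}\label{bars}
\min\{\tilde u^0,\tilde u^1\}-C_0\le\bar p\cdot x\le v+C_0
\end{equation}
for some $C_0$. Let $I_k$ be the line $\{x_2=0\}$ for even $k$, and the line $\{(P^1-P^0)\cdot x=0\}$ for odd $k$. The set $\{\tilde u^0=\tilde u^1\}$ lies within some distance $m$ of $I_1$.

\step{1} We define $V$. For $k\ge1$, let $T_k=2^{k^2}$ and
\[
S_k=\{y\in\Z^2:|y|\le T_k,\ \dist(y,I_k)\le m+2\}.
\]
Independently for all $k\geq1$ and $z\in\Z^2$, select the set $z+S_k$ with probability $T_k^{-2}$. We call a selected set a segment of generation $k$. Since $\#S_k\le CT_k$, almost surely every site lies in finitely many segments. Let $\kappa_y=1$ if $y$ lies in some segment and the largest such generation is even. Otherwise let $\kappa_y=0$. Take a smooth $\phi\ge0$ supported in $(-1,1)^2$ with $\sum_y\phi(\cdot-y)=1$, and set
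\[
V(x)=\Lambda-(\Lambda-V_0(x))\sum_{y\in\Z^2}\kappa_y\phi(x-y).
\]
Then $V_0\le V\le\Lambda$. As a factor of an i.i.d.\ field, $V$ is stationary and ergodic under $\Z^2$. An independent uniform shift in $[0,1)^2$ makes it stationary and ergodic under $\R^2$. The shift changes the points $z$ below by a bounded amount, so we omit it.

\step{2} The probability that $B_{2T_k}$ meets a segment of generation larger than $k$ is at most $C\sum_{j>k}T_k/T_j\le C4^{-k}$. For fixed $\theta>0$, consider the events that some $z+S_k$ with $|z|\le\theta T_k$ is selected. They are independent, and their probabilities are bounded away from $0$. We apply the two Borel--Cantelli lemmas. Almost surely, for each parity, there are $k\to\infty$ of that parity and points $z=z(k)$ with $|z|=o(T_k)$, such that $z+S_k$ is selected and meets no segment of a later generation.

Consider such a large $k$, and work in $B_{T_k/2}$. If $k$ is even, then $V=V_0$ for $|x_2-z_2|\le1/4$. So $V$ has the same oscillation as $V_0$. Moreover $V\le W(\cdot-z)$, and hence
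\[
H(Dv(\cdot-z))\ge V+\delta.
\]
If $k$ is odd, then $V=\Lambda$ on $z+\{\tilde u^0=\tilde u^1\}$. Let $w=\min\{\tilde u^0,\tilde u^1\}$. Using (C3) on this set and \eqref{tilde} off it, we get
\[
H(Dw(\cdot-z))\le V-\delta.
\]

\step{3} There is $C_1$ with $|u^\ep(\cdot,t)-g|\le C_1t$ for all $\ep$. Let $\ep=4/T_k$ with $k$ even as above. For a small $\eta>0$ independent of $k$, the function
\[
\ep v\left(\frac x\ep-z\right)+\ep(\bar p\cdot z+C_0)+\eta|x|^2-\frac{\delta t}2
\]
is a supersolution of the equation in \eqref{HJ} for $x\in B_1$. By \eqref{bars}, it lies above $u^\ep$ on the parabolic boundary of $B_1\times(0,t_0)$, where $t_0=\eta/(C_1+\delta)$. Since $\ep z\to0$, comparison gives $u^\ep(0,t)\le-\delta t/2+o(1)$ for $t\le t_0$. For odd $k$, the subsolution
\[
\ep w\left(\frac x\ep-z\right)+\ep(\bar p\cdot z-C_0)-\eta|x|^2+\frac{\delta t}2
\]
gives $u^\ep(0,t)\ge\delta t/2-o(1)$ in the same way.
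\end{proof}

\section{Star-shaped Hamiltonians}\label{sec:star}

\begin{thm}\label{thm:star}
If $H\in C(\R^2)$ is coercive and star-shaped, then $H-V$ is regularly homogenizable for every random potential $V$.
\end{thm}

\subsection{Reduction to one level}
We may assume that $p_0=0$, $H(0)=0$ and $\operatorname{ess\,inf}V=0$. Adding $\kappa|p|$ to $H$ changes $\lambda v_\lambda(\cdot,p)$ by $O(\kappa)$, uniformly in $\lambda$. So we may also assume that, for some $\kappa>0$,
\begin{equation}\label{strict}
H(sp)\le H(p)-\kappa(1-s)|p|\quad\text{for }s\in[0,1],\ p\in\R^2.
\end{equation}
We regard the law $\bP$ of $V$ as a measure on a compact, translation invariant set of nonnegative functions, with the topology of locally uniform convergence. Define
\[
H_*(p)=\inf_R\liminf_{\lambda\to0}\min_{\ol B_{R/\lambda}}(-\lambda v_\lambda),\qquad
H^*(p)=\sup_R\limsup_{\lambda\to0}\max_{\ol B_{R/\lambda}}(-\lambda v_\lambda).
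\]
These functions are continuous in $p$, uniformly in $V$, and they do not change when $V$ is translated. By ergodicity they are almost surely deterministic. We must show that $H_*=H^*$.

Note that $H_*\ge0$. Indeed, $\lambda v_\lambda\le V$ and the $v_\lambda$ are uniformly Lipschitz. By the ergodic theorem, for every $\eta>0$, all points of $B_{R/\lambda}$ are within $o(1/\lambda)$ of $\{V<\eta\}$.

Fix $\mu>0$ and consider
\begin{equation}\label{E}
H(Du)=V+\mu.
\end{equation}
Let $C_0$ be a Lipschitz bound for its subsolutions, and choose $c_0>0$ with $h^+(c_0)\le\mu/2$. Let $w$ solve \eqref{E}, and let $\beta\in C^1(\R)$ and $\delta\in(0,1]$. With $\delta'=\min\{\mu/2,\kappa c_0\delta\}$, the chain rule and \eqref{strict} give
\begin{equation}\label{chain}
\begin{cases}
H(D\beta(w))\ge V+\mu+\delta'&\text{if }\beta'\ge1+\delta,\\
H(D\beta(w))\le V+\mu-\delta'&\text{if }0\le\beta'\le1-\delta.
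\end{cases}
\end{equation}

We call a vector $q$ \emph{attained} if, for almost every $V$, there are solutions $u_L$ of \eqref{E} in $B_L$ with $\sup_{B_L}|u_L-q\cdot x|=o(L)$ as $L\to\infty$.

\begin{lem}\label{lem:att}
Let $q$ be a limit of attained vectors. Then $H^*(sq)<\mu$ for $0\le s<1$, $H_*(sq)>\mu$ for $s>1$, and $H_*(q)=H^*(q)=\mu$. In particular $q\ne0$, and each ray from the origin contains at most one such vector.
\end{lem}

\begin{proof}
Let $q$ be attained and $s<1$. By \eqref{chain}, $su_L$ is a subsolution at the level $\mu-\delta'$, where $\delta'$ does not depend on $q$. Fix $\eta,R>0$. For $|x_0|\le R/\lambda$, consider
\[
su_L(x)-sq\cdot x-\frac{\mu-\delta'+\eta}\lambda-\tau(1+|x-x_0|^2)^{1/2}
\]
in $B_{R'/\lambda}(x_0)$, with $L=(R+R')/\lambda$. Take $\tau$ small, then $R'$ large, then $\lambda$ small. This function is then a subsolution of \eqref{disc} with $p=sq$, and it lies below $v_\lambda$ on the boundary. Comparing at $x_0$ and letting $\eta\to0$, we get $H^*(sq)\le\mu-\delta'$. The case $s>1$ is symmetric. The remaining claims follow from the continuity of $H_*$ and $H^*$.
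\end{proof}

\begin{prop}\label{prop:ray}
For every $\mu>0$, every ray from the origin contains a limit of attained vectors.
\end{prop}

This proves Theorem \ref{thm:star}. Indeed, if $H_*(p)<H^*(p)$, choose $\mu>0$ strictly between them. Then $p=sq$ for some $s\ge0$ and some $q$ as in Lemma \ref{lem:att}, and that lemma gives a contradiction.

\subsection{Ergodic slopes}
Let $\mathcal X$ be the compact space of pairs $(V,u)$, where $u$ is $C_0$-Lipschitz and $u(0)=0$. Write
\[
\tau_y(V,u)=\big(V(\cdot+y),\ u(\cdot+y)-u(y)\big).
\]
Let $\mathcal M$ be the set of $\tau$-invariant probability measures on $\mathcal X$ with first marginal $\bP$, under which $u$ almost surely solves \eqref{E} in $\R^2$. Since $\bP$ is ergodic, almost every ergodic component of a measure in $\mathcal M$ belongs to $\mathcal M$.

If $Q\in\mathcal M$ is ergodic, then $x\mapsto\int u(x)\,dQ$ is a linear function $q\cdot x$. Moreover,
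\begin{equation}\label{sublin}
u(x)=q\cdot x+o(|x|)\quad\text{as }|x|\to\infty,\quad Q\text{-almost surely}.
\end{equation}
Indeed, $u(kx)/k$ converges by Birkhoff's theorem. The Lipschitz bound makes the limit $\tau$-invariant and the convergence locally uniform in $x$. Let $\cR$ be the set of these slopes $q$. It is bounded and its elements are attained, so Lemma \ref{lem:att} applies to all of $\ol\cR$.

Fix a unit vector $e$. Let $d(x)=x\cdot e+L$ and $\Pi=\{d>0\}$. Let $m=m_L$ be the supremum of the subsolutions of \eqref{E} in $\R^2$ that vanish outside $\Pi$. By Perron's method, $m$ solves \eqref{E} in $\Pi$, and
\begin{equation}\label{mb}
c_0d\le m\le C_0d\quad\text{in }\Pi.
\end{equation}
For an integer $N\geq1$, let $D_L=\{-L<x\cdot e<NL,\ |x\cdot e^\perp|<NL\}$. Let $Q_L$ be the law of $\tau_x(V,m_L)$ when $x$ is uniform in $D_L$.

\begin{lem}\label{lem:emp}
For almost every $V$, all weak limit points of $Q_L$ as $L\to\infty$ belong to $\mathcal M$. Moreover, $\cR$ meets the half-plane $\{q\cdot e>0\}$.
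\end{lem}

\begin{proof}
For fixed $R$, the fraction of $D_L$ within distance $R$ of $\partial D_L$ tends to zero. So a limit point $Q$ is invariant. By the stability of viscosity solutions, it is carried by entire solutions of \eqref{E}. Its first marginal is $\bP$ by the ergodic theorem.

By \eqref{mb}, the average of $m(x+e)-m(x)$ over $D_L$ is at least $c_0-o(1)$. Hence $\int u(e)\,dQ\ge c_0$, and some ergodic component has a slope with $q\cdot e>0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ray}}
We may assume that the ray of $e$ misses $\ol\cR$. It then lies in a maximal open sector that misses $\ol\cR$. By Lemma \ref{lem:emp}, applied in every direction, the angle of this sector is less than $\pi$. Let $\bar q_1,\bar q_2$ be the points of $\ol\cR$ on its sides, and let $\bar q$ be the point where the ray of $e$ meets $[\bar q_1,\bar q_2]$. We show that $\bar q$ is attained by the functions $m_L-m_L(0)$.

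The idea is to compare $m$ with the maximum and the minimum of two solutions whose slopes are close to $\bar q_1$ and $\bar q_2$. By \eqref{chain}, contact can occur only where the two solutions agree. At most such points, $m$ is nearly affine with a slope in $\cR$, and this also excludes contact. The remaining points affect only a small set of values of the two solutions.

\step{1} Fix $\delta\in(0,1)$. Choose $q_i\in\cR$ close to $\bar q_i$, and define $\nu$ by $q_1\cdot\nu=q_2\cdot\nu=1$. The set $\ol\cR$ is compact, omits $0$, and meets each ray at most once. So if the $q_i$ are close enough, then $e=\alpha_1q_1+\alpha_2q_2$ with $\alpha_i>0$, and
\begin{equation}\label{cone}
|a_1+a_2-1|<\delta\quad\text{whenever } a_1q_1+a_2q_2\in\ol\cR\text{ and }a_1,a_2\ge0.
\end{equation}
Let $\psi^+(z)=\max_iq_i\cdot z$ and $\psi^-(z)=\min_iq_i\cdot z$. We claim that there is $c_1>0$ such that every $q\in\ol\cR$ admits unit vectors $z,z'$ with
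\begin{gather}
\psi^+(z)\le-c_1,\qquad q\cdot z\ge(1+\delta)\psi^+(z)+c_1,\label{z1}\\
q\cdot z'\le(1-\delta)\min\{\psi^-(z'),0\}-c_1.\label{z2}
\end{gather}
By compactness, it is enough to obtain strict inequalities with $c_1=0$ for each $q=a_1q_1+a_2q_2$. If $a_1,a_2\ge0$, take $z,z'$ in the direction $-\nu$ and use \eqref{cone}. If $a_1<0$, take the directions with $(q_1\cdot z,q_2\cdot z)=(-1,-s)$ for a small $s>0$, and $(q_1\cdot z',q_2\cdot z')=(1,0)$. The case $a_2<0$ is symmetric.

Fix $x_0$ with $x_0\cdot e>-1$. Write $x_0=y_0+t_0\nu$ with $y_0\cdot e=-1$, so that $t_0>0$. We will prove that, almost surely,
\begin{equation}\label{goal}
(1-\delta)t_0\le\liminf_{L\to\infty}\frac{m_L(Lx_0)}L\le\limsup_{L\to\infty}\frac{m_L(Lx_0)}L\le(1+\delta)t_0.
\end{equation}
Below, $\eta>0$ is a small rational number, $r$ is a large integer depending on $\eta$, and $L$ is large depending on both. Constants do not depend on $\eta,r,L$. The points $x^*,x'$ in Steps 4 and 5 will lie in a ball $B_{CL}$ with $C$ independent of $N$. We fix $N$ larger than this $C$. By Lemma \ref{lem:emp}, it suffices to prove \eqref{goal} along a sequence for which $Q_L\to Q\in\mathcal M$.

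\step{2} Let $Q_i\in\mathcal M$ be ergodic with slope $q_i$. For almost every $V$, we can choose solutions $w_i$ so that $(V,w_i)$ satisfies \eqref{sublin}, and satisfies the ergodic theorem for $Q_i$ for the countably many events in \eqref{G2} below. Call $x$ \emph{$(\eta,r)$-good} if
\begin{align}
|m(x+z)-m(x)-q\cdot z|&<\eta r&&\text{for some }q\in\cR\text{ and all }|z|\le r,\label{G1}\\
|w_i(x+z)-w_i(x)-q_i\cdot z|&\le\eta\max\{r,|z|\}&&\text{for }i=1,2\text{ and all }z.\label{G2}
\end{align}
Otherwise call it \emph{bad}.

Condition \eqref{G1} says that $\tau_x(V,m)$ lies in an open subset of $\mathcal X$. By \eqref{sublin} and the ergodic decomposition, the $Q$-measure of this set tends to $1$ as $r\to\infty$. Likewise, the $Q_i$-probability of \eqref{G2} tends to $1$. So for large $r$, and then large $L$, the points of $D_L$ that are not $(\eta/4,2r)$-good have area at most $\eta^2L^2$.

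A point within distance $r$ of an $(\eta/4,2r)$-good point is $(\eta,r)$-good. Consider a maximal $2r$-separated set of bad points in $D_L$. The balls of radius $r$ around them are disjoint and contain no $(\eta/4,2r)$-good point. Hence the bad points of $D_L$ are covered by at most $C\eta^2L^2/r^2$ balls of radius $2r$.

\step{3} Define maps $X,Y:\R^2\to\R^2$ by
\[
X_i=q_i\cdot(x-Ly_0),\qquad Y_1=w_1-Lq_1\cdot y_0,\qquad Y_2=w_2-Lq_2\cdot y_0+\sigma,
\]
where $\sigma\in[0,\eta L]$ is to be chosen. The images under $Y$ of the balls from Step 2, enlarged by $2r$, lie in finitely many closed discs of total area at most $C\eta^2L^2$. Changing $\sigma$ translates these discs vertically. Let $J$ be the set of $t$ for which $(t,t)$ lies in one of the discs. By Fubini's theorem, we can choose $\sigma$ so that $|J|\le C\eta L$. The set $J$ is a finite union of closed intervals, and
\begin{equation}\label{J}
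x\in D_L\text{ is bad and }Y(x)=(t,t)\quad\Longrightarrow\quad[t-r,t+r]\subset J.
\end{equation}
Fix a continuous function $\phi$ with $\mathbf 1_J\le\phi\le1$ and $\int\phi\le C\eta L$.

By \eqref{sublin}, $|Y-X|\le\eta(2L+|X|)$ in $\R^2$ for large $L$. In particular, $Y$ is onto by Brouwer's theorem. Let $\Psi^+=\max_iY_i$ and $\Psi^-=\min_iY_i$. Since $d=\alpha_1X_1+\alpha_2X_2$ with $\alpha_i>0$, there is $t_-=C\eta L$ such that
\begin{align}
|X|&\le C(\Psi^++2\eta L)&&\text{on }\ol\Pi,\label{P1}\\
|X|&\le Cd\ \text{ and }\ d>r&&\text{on }\{\Psi^-\ge t_-\}.\label{P2}
\end{align}
Also $|\Psi^\pm(Lx_0)-t_0L|\le C\eta L$. Put $t_+=(t_0+1)L$.

\step{4} We prove the upper bound. For a constant $K$ chosen below, let
\[
\beta(t)=(1+\delta)t+K\int_0^t\phi+\frac{(t-t_+)_+^2}L.
\]
We claim that $m-\beta(\Psi^+)\le C\eta L$ on $\ol\Pi$. By \eqref{mb} and \eqref{P1}, this function has a maximum point $x^*$. We may assume that the maximum is positive. The quadratic term then gives $t^*:=\Psi^+(x^*)\le CL$ and $|x^*|\le CL$. Since $t^*\ge-2\eta L$, the claim holds if $d(x^*)\le r$. So assume that $d(x^*)>r$.

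If $Y_1(x^*)\ne Y_2(x^*)$, then $m-\beta(Y_i)$ has a local maximum at $x^*$ for some $i$. This contradicts \eqref{chain} and strict comparison. Hence $Y(x^*)=(t^*,t^*)$.

Suppose that $x^*$ is good. Take $q$ from \eqref{G1} and $z$ from \eqref{z1}. From $x^*$ to $x^*+rz$, the increment of $\Psi^+$ is at most $r(\psi^+(z)+\eta)<0$. As $\beta'\ge1+\delta$, the increment of $m-\beta(\Psi^+)$ is at least
\[
r(q\cdot z-\eta)-(1+\delta)r(\psi^+(z)+\eta)\ge r(c_1-3\eta)>0.
\]
This is impossible, so $x^*$ is bad.

Let $t'$ be the left endpoint of the component of $J$ that contains $t^*$. By \eqref{J}, $r\le t^*-t'\le C\eta L$. Suppose that $t'\ge t_-$, and choose $x'$ with $Y(x')=(t',t')$. Then $|x'|\le CL$, and $x'\in D_L$ by \eqref{P2}. By \eqref{J}, $x'$ is good. Applying \eqref{G2} at $x'$, we get $|x^*-x'|\le C_2(t^*-t')$, where $C_2$ depends only on $q_1,q_2$. With $K=C_0C_2$, this gives
\[
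m(x^*)-m(x')\le K(t^*-t')<\beta(t^*)-\beta(t'),
\]
which contradicts the choice of $x^*$. Therefore $t'<t_-$ and $t^*\le C\eta L$. By \eqref{mb} and \eqref{P1}, $m(x^*)\le C\eta L$, and the claim follows.

Evaluating at $Lx_0$, we obtain $m(Lx_0)\le(1+\delta)t_0L+C\eta L$.

\step{5} We prove the lower bound. Choose a continuous $\vartheta$ supported in $[t_-,t_+]$ with $0\le\vartheta\le1-\phi$ and $\int_0^{t_+}(1-\vartheta)\le C\eta L$. Let $\theta(t)=(1-\delta)\int_0^t\vartheta$. We claim that $m\ge\theta(\Psi^-)$ on $\ol\Pi$.

If not, then by \eqref{mb} and \eqref{P2}, $m-\theta(\Psi^-)$ has a negative minimum at a point $x^*$ with $d(x^*)>r$ and $|x^*|\le CL$. As before, \eqref{chain} forces $Y_1(x^*)=Y_2(x^*)$.

If $x^*$ is bad, then $\theta(\Psi^-)$ is constant near $x^*$ by \eqref{J}. So $m$ has a local minimum in $\Pi$, which is impossible since $H(0)<V+\mu$. If $x^*$ is good, take $q$ from \eqref{G1} and $z'$ from \eqref{z2}. From $x^*$ to $x^*+rz'$, the increment of $m-\theta(\Psi^-)$ is at most
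\[
r(q\cdot z'+\eta)-(1-\delta)r\min\{\psi^-(z')-\eta,0\}\le r(2\eta-c_1)<0.
\]
This is again impossible, and the claim follows. Hence $m(Lx_0)\ge(1-\delta)t_0L-C\eta L$.

\step{6} Letting $L\to\infty$ and then $\eta\to0$, we obtain \eqref{goal}. Now let $\delta\to0$ and $q_i\to\bar q_i$ along a sequence. Then
\[
t_0=\frac{x_0\cdot e+1}{\nu\cdot e}\longrightarrow|\bar q|(x_0\cdot e+1).
\]
The functions $m_L$ are uniformly Lipschitz. So, almost surely, $m_L(Lx)/L\to\bar q\cdot x+|\bar q|$ uniformly in $B_1$. Thus $\bar q$ is attained.\qed

\section{The criterion and some questions}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{thm:star} shows that (i) implies (ii), and (ii) implies (iii). Assume (i) with $p_0=0$, and let $w$ be a periodic corrector at $p$. For $s\in[0,1]$, the function $s(p\cdot x+w)$ is a subsolution at the level $\ol H(p)$. So $\ol H(sp)\le\ol H(p)$, which gives (iv).

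Suppose that (i) fails. If $H$ has more than one minimum point, then (H3) holds. Otherwise, translating in $p$ and adding a constant, we may assume \eqref{uniq}. This only adds an affine function to $u^\ep$, and Theorem \ref{thm:ran} allows unbounded data. The reflection in (H2) fixes $0$. Lemma \ref{lem:hex} gives an overhang, and its mirror image is an overhang of the opposite sign. So (H4) holds. In both cases, Theorems \ref{thm:per} and \ref{thm:ran} show that (iv) and (iii) fail.
\end{proof}

\begin{rem}
Let $H(p)=\varphi(|p|)$, where $\varphi(r)>\varphi(0)$ for $r>0$ and $\varphi$ is not monotone. This includes every profile satisfying condition (H8) of \cite{QTY}. Then (H4) holds. Theorem \ref{thm:per} shows that a large oscillation of $V$ does not force $\ol H$ to be quasiconvex, contrary to \cite[Conjecture 1]{QTY}. Theorem \ref{thm:ran} contradicts \cite[Conjecture 2]{QTY}. The double well $\min\{|p-e_1|,|p+e_1|\}$ satisfies (H3), so the answer to \cite[Question 4]{QTY} is negative.
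\end{rem}

The construction of Section \ref{sec:per} uses overhangs of both signs, through \eqref{signs}. Without (H2), Lemma \ref{lem:hex} provides only one. Under (H1), the only Hamiltonians that our results leave undecided are thus the non-star-shaped ones with a unique minimum point whose overhangs all have the same sign.

\begin{quest}
Is there a coercive $H\in C(\R^2)$ with a unique minimum point that is not star-shaped and still homogenizes in every random potential?
\end{quest}

Our potentials take values close to $\min H$ as well as large values. For a single well such as \eqref{ros}, the failure is therefore produced by strong disorder, in contrast with the local mechanism of \cite{Z,FS}.

\begin{quest}
Let $H$ be given by \eqref{ros}. Is $H-V$ regularly homogenizable whenever the oscillation of $V$ is small enough?
\end{quest}

\begin{thebibliography}{99}

\bibitem{AC} S. Armstrong, P. Cardaliaguet, \emph{Stochastic homogenization of quasilinear Hamilton--Jacobi equations and geometric motions}, J. Eur. Math. Soc. 20 (2018).

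\bibitem{AS} S. N. Armstrong, P. E. Souganidis, \emph{Stochastic homogenization of level-set convex Hamilton--Jacobi equations}, Int. Math. Res. Not. (2013).

\bibitem{ATY1} S. N. Armstrong, H. V. Tran, Y. Yu, \emph{Stochastic homogenization of a nonconvex Hamilton--Jacobi equation}, Calc. Var. Partial Differential Equations 54 (2015).

\bibitem{ATY2} S. N. Armstrong, H. V. Tran, Y. Yu, \emph{Stochastic homogenization of nonconvex Hamilton--Jacobi equations in one space dimension}, J. Differential Equations 261 (2016).

\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada, \emph{Euler hydrodynamics of one-dimensional attractive particle systems}, Ann. Probab. 34 (2006).

\bibitem{CS} P. Cardaliaguet, P. E. Souganidis, \emph{On the existence of correctors for the stochastic homogenization of viscous Hamilton--Jacobi equations}, C. R. Math. Acad. Sci. Paris 355 (2017), 786--794.

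\bibitem{DS} A. Davini, A. Siconolfi, \emph{Exact and approximate correctors for stochastic Hamiltonians: the 1-dimensional case}, Math. Ann. 345 (2009).

\bibitem{FS} W. M. Feldman, P. E. Souganidis, \emph{Homogenization and non-homogenization of certain non-convex Hamilton--Jacobi equations}, J. Math. Pures Appl. 108 (2017).

\bibitem{Ga} D. Gale, \emph{The game of Hex and the Brouwer fixed-point theorem}, Amer. Math. Monthly 86 (1979).

\bibitem{G1} H. Gao, \emph{Random homogenization of coercive Hamilton--Jacobi equations in 1d}, Calc. Var. Partial Differential Equations 55 (2016).

\bibitem{G2} H. Gao, \emph{Stochastic homogenization of certain nonconvex Hamilton--Jacobi equations}, arXiv:1803.08633.

\bibitem{J} G. Jin, \emph{Adding viscosity can destroy stochastic homogenization of quasiconvex Hamilton--Jacobi equations}, arXiv:2612.01450.

\bibitem{KY} E. Kosygina, A. Yilmaz, \emph{Loss of quasiconvexity in the periodic homogenization of viscous Hamilton--Jacobi equations}, arXiv:2309.09343.

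\bibitem{LPV} P.-L. Lions, G. Papanicolaou, S. R. S. Varadhan, \emph{Homogenization of Hamilton--Jacobi equations}, unpublished (1987).

\bibitem{QTY} J. Qian, H. V. Tran, Y. Yu, \emph{Min-max formulas and other properties of certain classes of nonconvex effective Hamiltonians}, arXiv:1701.01065.

\bibitem{RT} F. Rezakhanlou, J. E. Tarver, \emph{Homogenization for stochastic Hamilton--Jacobi equations}, Arch. Ration. Mech. Anal. 151 (2000).

\bibitem{S} P. E. Souganidis, \emph{Stochastic homogenization of Hamilton--Jacobi equations and some applications}, Asymptot. Anal. 20 (1999).

\bibitem{Z} B. Ziliotto, \emph{Stochastic homogenization of nonconvex Hamilton--Jacobi equations: a counterexample}, Comm. Pure Appl. Math. 70 (2017).

\end{thebibliography}

\end{document}
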